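\documentclass[11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbb{A}}

\begin{document}

\title[A Gordon--Litherland inequality]{A Gordon--Litherland Inequality for the Colored Jones Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a number read off from the degree of the colored Jones polynomial of any knot obeys the same bound as the signature, in terms of any spanning surface, and that only checkerboard surfaces of alternating diagrams attain the bound. It follows that the colored Jones polynomial and the genus together detect special alternating knots, and that Kalfagianni's conjectured characterization of alternating knots holds for all semi-adequate knots. The proof combines skein theory with normal surfaces.
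\end{abstract}

\maketitle

\section{Introduction}

The colored Jones polynomial of a knot $K\subset S^3$ is a sequence of Laurent polynomials $J_K(n)$ in $q^{1/2}$. We use the unreduced version, whose value on the unknot is $(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$.

For an alternating knot both ends of these polynomials are governed by the checkerboard surfaces. Their slopes and Euler characteristics give the degrees \cite{fkp,kt}. The extreme coefficients stabilize to a head and a tail, as conjectured by Dasbach and Lin \cite{dl} and proved by Armond \cite{ar} and by Garoufalidis and L\^e \cite{gl}. These results rest on having a diagram in which the extreme terms of a state sum do not cancel. In this paper we work in the opposite direction, from the degree of $J_K(n)$ for an arbitrary knot to the existence of an alternating diagram.

Garoufalidis \cite{g1} proved that for large $n$
$$4\max\deg_q J_K(n)=r(n)\,n^2+2x(n)\,n+c(n),$$
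where the three coefficients are periodic and rational.

\begin{definition}
Let $(r,x)$ be the lexicographically largest value of $(r(n),x(n))$, so that $r$ is the largest Jones slope of $K$. We set
$$\rho(K)=\frac r2+x-1.$$
\end{definition}

For an alternating knot $\rho(K)=-\sigma(K)$, where $\sigma$ is the signature. For the positive torus knot $T(a,b)$ one has $r=ab$ and $x=0$, so $\rho=ab/2-1$. This is in general not $-\sigma$.

Gordon and Litherland \cite{gli} showed that $-\sigma(K)\le r_F/2+b_1(F)$ for every spanning surface $F$, orientable or not, with boundary slope $r_F$. Our main theorem says that $\rho$ satisfies the same inequality, and that for $\rho$ the case of equality characterizes alternating knots.

\begin{theorem}\label{thmmain}
Let $K$ be a nontrivial knot and let $F$ be a spanning surface for $K$. Then
$$\rho(K)\le \frac{r_F}{2}+b_1(F).$$
Equality holds if and only if $F$ is isotopic to the negative definite checkerboard surface of an alternating diagram of $K$.
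\end{theorem}

Write $\bar K$ for the mirror image of $K$ and $g(K)$ for its Seifert genus. A knot is special alternating if it has an alternating diagram with an orientable checkerboard surface.

\begin{corollary}\label{corgenus}
Every nontrivial knot satisfies $\max\{\rho(K),\rho(\bar K)\}\le 2g(K)$. Equality holds if and only if $K$ is special alternating.
\end{corollary}

For example, $2g-\rho=(a-2)(b-2)/2$ for $T(a,b)$. Knot Floer homology detects the genus \cite{os}, so together with the colored Jones polynomial it detects special alternating knots among all knots.

Kalfagianni \cite[Conjecture 1.2]{k} conjectured that $K$ is alternating if and only if its Jones period is one and, for some integer $c$,
\begin{equation}\label{span}
2\max\deg_q J_K(n)-2\min\deg_q J_K(n)=c\,n^2+(2-c)\,n-2.
\end{equation}
These conditions imply $\rho(K)+\rho(\bar K)=0$. She deduced the conjecture from Howie's theorem \cite{h} whenever the degrees at both ends are realized by spanning surfaces, and in particular for adequate knots. With Theorem \ref{thmmain} one end is enough.

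\begin{corollary}\label{corad}
Let $K$ be a nontrivial knot which is $A$-adequate or $B$-adequate, or more generally which has, after possibly passing to the mirror image, a spanning surface $F$ with $r_F/2+b_1(F)=-\rho(\bar K)$. Then $\rho(K)+\rho(\bar K)\le 0$, with equality if and only if $K$ is alternating. In particular Kalfagianni's conjecture holds for $K$.
\end{corollary}

We do not prove her conjecture for all knots, since our argument needs one spanning surface to start from.

The slope conjectures \cite{g2,kt} predict that $(r,x)$ comes from an essential surface. We neither assume nor prove them. We show that $(r,x)$ is controlled by a normal surface, possibly compressible and with many sheets, which meets $F$ efficiently. We then count its disk faces. The resulting inequality has the shape of one proved for Montesinos knots by Ichihara and Mizushima \cite{im}. When it is sharp we reduce to a single sheet, where the characterizations of alternating knots by Greene \cite{gr} and Howie \cite{h} apply.

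\subsection{Plan of paper}
Section \ref{background} collects what we need about surfaces and skein modules. Section \ref{main} produces the normal surface from the colored Jones polynomial. Section \ref{proof} counts its disk faces and proves Theorem \ref{thmmain} and the corollaries.

\section{Background}\label{background}

\subsection{Spanning and Normal Surfaces}
From now on $K$ is nontrivial and $M$ is its exterior. A spanning surface is a connected properly embedded surface $F\subset M$ whose boundary is one curve of integral slope $r_F$. Its Gordon--Litherland form has signature $\sigma(F)$, and by \cite{gli}
\begin{equation}\label{GL}
\sigma(K)=\sigma(F)-r_F/2 .
\end{equation}
The checkerboard surfaces of an alternating diagram are definite of opposite signs. Conversely, a positive definite and a negative definite spanning surface for $K$ are isotopic to the checkerboard surfaces of an alternating diagram \cite[Theorem 1.1]{gr}.

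If $K$ has an $A$-adequate diagram with all-$A$ state surface $S_A$, then the pair $(r,x)$ of $\bar K$ is $(-r_{S_A},\chi(S_A))$; see \cite{fkp,kt}. Thus
\begin{equation}\label{adequate}
\rho(\bar K)=-r_{S_A}/2-b_1(S_A).
\end{equation}
For a reduced alternating diagram $S_A$ is the negative definite checkerboard surface. So (\ref{GL}) and (\ref{adequate}) give $\rho=-\sigma$ for alternating knots.

Fix a spanning surface $F$ and let $Y$ be $M$ cut along $F$. The closed surface $\partial Y$ has genus $b_1(F)$. It is the union of a double cover of $F$ and the annulus $\bA$ obtained by cutting $\partial M$ along $\partial F$.

Triangulate $\partial M\cup F$ with a single vertex, so that $\partial F$ is an edge. Extend this over $Y$, using new interior vertices, so that no new face has two sides on $\partial Y$. We get a triangulation of $M$, not necessarily simplicial, in which every interior face has at most one side on $\partial M$.

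Nonnegative multiples $w_e$ of $4$ are the edge weights of an orientable normal surface if they satisfy the following conditions.
\begin{itemize}
\item[(T)] The triangle inequalities hold in every face.
\item[(Q)] In every tetrahedron, the largest of the three sums of weights of opposite edges occurs at least twice.
\end{itemize}
The \emph{number of sheets} of a surface is the geometric intersection number of its boundary with the meridian. The \emph{trace} of a normal surface is the normal curve system $\beta$ in which it meets $\partial Y$. The trace depends only on the weights of the edges in $\partial M\cup F$.

\begin{definition}
Let $\beta$ be a normal curve system on $\partial Y$. A \emph{wave} is an arc $\kappa\subset\partial\bA$ between consecutive points of $\beta$, containing no vertex, with two properties. Both ends of $\kappa$ meet the same component $f$ of $\beta$ from the same side, and $\kappa$ together with an arc of $f$ bounds a disk in $Y$.
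\end{definition}

\subsection{Skein Theory}
Let $\cS(Z)$ be the Kauffman bracket skein module of an oriented $3$-manifold $Z$ over $\mathbb{Q}(A)$, where $q=A^{-4}$. We also use skein modules of tangles with fixed endpoints. For a Puiseux series $f$ in $A$, let $d(f)$ be its lowest exponent.

Relations in $\cS(M)$ give recursions for $J_K$, as in \cite{fgl}. To $\xi\in\cS(M)$ associate the sequence $\phi_\xi(n)$, the bracket in $S^3$ of $\xi$ together with the $0$-framed knot $K$ decorated by the $(n-1)$-st Jones--Wenzl idempotent. The empty link gives $\pm J_K(n)$. By \cite{fg}, adding a simple closed curve of slope $m/l$ on $\partial M$ changes $\phi(n)$ to
$$\pm\bigl(A^{m(2n+l)}\phi(n+l)+A^{-m(2n-l)}\phi(n-l)\bigr).$$
So it changes $\psi(n)=A^{rn^2}\phi(n)$ to
\begin{equation}\label{action}
\pm\bigl(A^{(m-rl)(2n+l)}\psi(n+l)+A^{-(m-rl)(2n-l)}\psi(n-l)\bigr).
\end{equation}

Next let $\Xi$ be a closed oriented surface with finitely many disjoint simple closed curves $c_e$, $e\in I$. For a link $a$ in $\Xi\times[0,1]$ in general position, let $j_e(a)$ be its number of intersections with $c_e\times[0,1]$. Remove one point from each $c_e$, and enough further points that the $c_e$ become edges of an ideal triangulation. Let $\cA$ be the skein algebra of the punctured surface.

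The normal multicurves form a basis of $\cA$. A link is a combination of multicurves whose normal coordinates are at most its own intersection numbers. In a product of two multicurves, the multicurve whose coordinates are the sum of theirs occurs with coefficient a power of $A$; see \cite[Section 3]{fkl}.

A \emph{weight} is a vector $w\in\mathbb{R}_{\ge0}^I$. It filters $\cA$, a multicurve $a$ having degree $w\cdot j(a)$. The associated graded ring $G_w$ depends, as a ring, only on which $w_e$ are positive. It is graded by $j_e$ for each such $e$. It is also left Noetherian. Indeed, filtering it further by the sum of all normal coordinates gives a ring generated by finitely many elements that commute up to scalars.

Let $X$ be a cyclic left $\cA$-module with a chosen generator. For $\xi\in X$, let $\deg_w\xi$ be the least degree of a representative of $\xi$ in $\cA$, and call a representative of that degree \emph{$w$-minimal}.

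\section{The Main Lemma}\label{main}

The goal of this section is the following result.

\begin{theorem}\label{normal}
There is an orientable normal surface $S$ with boundary slope $r$ and $s>0$ sheets such that $S$ has no closed component, the trace of $S$ has no wave, and $\chi(S)\ge xs$.
\end{theorem}

The idea is that if there were no such surface, then $\cS(M)$ would contain a relation incompatible with the degree of $J_K(n)$. We find this relation in the complement of the edges, where the skein algebra of a surface acts. Belletti and Detcherry \cite{bd} use the action of a Heegaard surface in a similar spirit to prove finiteness theorems. The edges will be drilled in two stages, because the disk of a wave may meet the edges inside $Y$.

Let $E_1$ be the set of interior edges of $F$, and $E_2$ the set of all interior edges of $M$. Let $Z_i$ be $M$ with an open neighborhood of the edges in $E_i$ and their endpoints removed. On $\partial Z_i$ we have a meridian $c_e$ of each $e\in E_i$, and a normal curve $\gamma\subset\partial M$ of slope $r$. Let $\cA_i$ be the algebra defined by these curves, and let $X_i\subset\cS(Z_i)$ be the $\cA_i$-module generated by the empty link. It is spanned by \emph{collar links}, that is, links in a collar of $\partial Z_i$.

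A \emph{weight on $Z_i$} will mean a rational weight with $w_\gamma=1$. We extend it to the three edges of $\partial M$ by $w_e=|e\cap\gamma|$. Let $\lambda$ be a product of curves on $\partial M$, one parallel to each boundary edge of positive weight. Put $k_0=j_\gamma(\lambda^N)$, where $N$ will be large.

\begin{definition}
Let $w$ be a weight on $Z_i$. We write $\xi\prec_w k$ if there is a number $J$ such that
$$\deg_w(a\xi)\le w\cdot j(a)+k$$
for every collar link $a$ which has $j_e(a)\ge J$ for all $e\in E_i$ with $w_e>0$.
\end{definition}

Theorem \ref{normal} is a consequence of four lemmas.

\begin{lemma}\label{algebra}
Let $X$ be a cyclic $\cA$-module, let $E\subset I$, and let $u$ be a rational weight which vanishes on $E$. There are a constant $C\ge0$ and a finite set $W$ of rational weights, equal to $u$ outside $E$, with the following property. Let $J$ be given, and let $\xi\ne0$ have a representative disjoint from the curves $c_e$, $e\in E$. Then $\xi$ has such a representative of $u$-degree at most
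$$\deg_w(a\xi)-w\cdot j(a)+C,$$
for some $w\in W$ and some link $a$ which has $j_e(a)\ge J$ for all $e\in E$ with $w_e>0$.
\end{lemma}

\begin{lemma}\label{euler}
Let $R$ be a connected orientable surface, properly embedded in an oriented $3$-manifold, with boundary curves $y_1,\dots,y_n$, $n\ge1$. Define the polynomial $P_k$ by
$$P_k(t_1+t_1^{-1},\dots,t_n+t_n^{-1})=\prod_{\epsilon\in\{\pm1\}^n}\bigl(t_1^{2\epsilon_1}\cdots t_n^{2\epsilon_n}-A^{4(k+\chi(R))}\bigr).$$
If a link $L$ meets $R$ in $k\ge2$ points, then $P_k(y_1,\dots,y_n)L$ is a combination of links which meet $R$ in fewer than $k$ points and agree with $L$ outside a neighborhood of $R$.
\end{lemma}

\begin{lemma}\label{absorb}
Let $w$ be a weight on $Z_2$, and suppose that a multiple $Dw$ gives the edge weights of a normal surface $S$. If a link $L\subset Z_2$ meets $S$ in $k$ points, then $L\prec_w k/D$.
\end{lemma}

\begin{lemma}\label{reduce}
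Let $w$ be a weight on $Z_i$, and suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Condition {\rm (T)} fails in some face, which lies in $F$ if $i=1$.
\item[(b)] $i=2$ and {\rm (Q)} fails.
\item[(c)] $i=1$ and a multiple $Dw$ gives a normal curve system on $\partial Y$ with a wave.
\end{enumerate}
Then for every $\mu$ we have $\lambda^N\prec_w k_0-\mu$ for all large $N$.
\end{lemma}

Lemma \ref{algebra} is modeled on Rees's valuation theorem \cite{re}. Its proof uses standard arguments with Gr\"obner bases and the Artin--Rees lemma.

\begin{proof}[Proof of Lemma \ref{algebra}]
\emph{Step 1.} Let $w$ be a weight, and let $z\in\mathbb{R}^I$ be such that $w+\varepsilon z\ge0$ for small $\varepsilon>0$. We claim that for all sufficiently small $\varepsilon$, every $\xi\in X$ has a representative which is minimal for both $w$ and $w+\varepsilon z$.

Order the pairs $(w\cdot j,z\cdot j)$ lexicographically. They are well ordered, since fixing $w\cdot j$ bounds $j_e$ when $w_e>0$, and $z_e\ge0$ otherwise. Leading forms for this order lie in the Noetherian ring $G_{w+\varepsilon z}$. So the annihilator of the generator contains elements $g_1,\dots,g_m$ whose leading forms generate the leading forms of all its elements. Take $\varepsilon$ so small that the $(w+\varepsilon z)$-degree of each $g_i$ is attained on its leading form.

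Among the $(w+\varepsilon z)$-minimal representatives of $\xi$, let $a$ be lexicographically least. If $a$ were not $w$-minimal, its leading form would be that of an element of the annihilator. We could then cancel it by subtracting left multiples of the $g_i$, without raising the $(w+\varepsilon z)$-degree. This contradicts the choice of $a$.

\emph{Step 2.} Fix $e\in I$ and a weight $w$ with $w_e>0$. Call $\xi\neq 0$ \emph{active} at $w$ if there are multicurves $a$ with $j_e(a)$ arbitrarily large and
$$\deg_w(a\xi)=w\cdot j(a)+\deg_w\xi.$$
We claim that there is a number $n(w)$ such that, if $\xi$ is not active, then every $w$-minimal representative of $\xi$ has a top degree term with $j_e<n(w)$.

Let $\mathfrak{i}_n\subset G_w$ be the two-sided ideal spanned by the multicurves with $j_e\ge n$. Let $\bar X$ be the associated graded module of $X$, and let $T$ be the submodule of elements killed by some $\mathfrak{i}_n$. Since $T$ is finitely generated, it is killed by one ideal $\mathfrak{i}_{n_1}$.

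The ring $\bigoplus_n\mathfrak{i}_n$ is the part of $j_e$-degree zero of a polynomial ring over $G_w$ in two variables of degree $-1$, so it is left Noetherian. Hence $\bigoplus_n (T\cap\mathfrak{i}_n\bar X)$ is generated in degrees at most some $n_2$. It follows that $T\cap\mathfrak{i}_n\bar X=0$ for $n=n_1+n_2$. If $\xi$ is not active, its leading form is a nonzero element of $T$, so it does not lie in $\mathfrak{i}_n\bar X$. This proves the claim.

\emph{Step 3.} Fix $e$ and a rational weight $w$. For $0\le\theta\le w_e$, let $w^\theta$ be $w$ with $w_e$ replaced by $\theta$. The function $f(\theta)=\deg_{w^\theta}\xi$ is nondecreasing. We claim that
\begin{equation}\label{oneedge}
f(w_e)\le f(\theta)+O(1)
\end{equation}
for some $\theta$ in a fixed finite set of rationals such that either $\theta=0$ or $\xi$ is active at $w^\theta$. The finite set and the implied constants do not depend on $\xi$.

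Suppose that $\theta_1<\theta_2$, that $\xi$ has a representative minimal for both, and that $\xi$ is not active at $\theta_2$. The term given by Step 2 shows that
\begin{equation}\label{step}
f(\theta_2)\le f(\theta_1)+O(1).
\end{equation}
By Step 1, each $\theta$ has a neighborhood $[\theta^-,\theta^+]$ in $[0,w_e]$ with rational ends such that common minimal representatives exist for $\theta^-,\theta$ and for $\theta,\theta^+$. We show that $f(\theta^+)\le f(\theta')+O(1)$, where $\theta'$ is either $\theta^-$ or a rational member of $\{\theta,\theta^+\}$ at which $\xi$ is active. For rational $\theta$ this follows from (\ref{step}).

Let $\theta$ be irrational, and suppose that $\xi$ is not active at $\theta^+$. All multicurves of $w^\theta$-degree $f(\theta)$ have the same value of $j_e$. In a representative minimal for $\theta$ and $\theta^+$, this value is at most the $j_e$ of any top term for $\theta^+$. By Step 2 it is bounded. A representative minimal for $\theta^-$ and $\theta$ then gives $f(\theta)\le f(\theta^-)+O(1)$, and (\ref{step}) gives $f(\theta^+)\le f(\theta^-)+O(1)$.

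Now cover $[0,w_e]$ by the interiors of finitely many such neighborhoods. Descending from $w_e$ until we reach an active point or $0$ proves (\ref{oneedge}).

\emph{Step 4.} Apply Step 1 to the indicator vector $1_E$, with $z=u$ and $\varepsilon$ rational. If $\xi$ has a representative disjoint from the $c_e$, $e\in E$, then it has one whose $u$-degree is $\deg_w\xi$, where $w=u+\varepsilon^{-1}1_E$.

Step 3 for one $e\in E$ gives
$$\deg_w\xi\le\deg_{w'}(a_1\xi)-w'\cdot j(a_1)+O(1).$$
Here $w'\le w$ comes from a finite set, and either $j_e(a_1)\ge J$, or $w'_e=0$ and $a_1$ is empty. Apply Step 3 to $w'$, $a_1\xi$ and the next element of $E$, and continue. The weights only decrease, so the product $a=\cdots a_2a_1$ has the required property.
\end{proof}

The next proof rests on the Heisenberg quotient of a surface braid group, familiar from abelian anyons; compare \cite{bps}.

\begin{proof}[Proof of Lemma \ref{euler}]
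Consider the skein algebra of tangles in $R\times[0,1]$ with $k$ endpoints at each end, modulo the tangles which meet some level in fewer than $k$ points. It suffices to show that $P_k(y_1,\dots,y_n)=0$ in this quotient.

Frame braids by a nowhere zero vector field on $R$. By the Kauffman relation, every counterclockwise half twist of two points is the same scalar $\tau\in\{A,A^{-1}\}$. For a loop based at one of the points, call the braid which pushes that point around the loop a \emph{push}. Conjugation by a half twist transfers a push to another point. Moving the loop across another point multiplies the push by $\tau^{\pm2}$.

Let $a$ and $b$ be loops crossing once, positively. Up to scalars we may push one point along $a$ and a different point along $b$. The commutator $aba^{-1}b^{-1}$ of these motions contracts to a small loop around their single collision. There the relative position of the two points is $(t_a,-t_b)$, where $t_a,t_b$ are the parameters along $a,b$. It turns once clockwise, so the commutator is $\tau^{-2}$. The loop $aba^{-1}b^{-1}$ has the one-holed torus around $a\cup b$ on its right. Therefore the push around the oriented boundary of this torus is $\tau^2$.

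Let $R$ have genus $g$. Let $B_i$ be the pushes of one point around the oriented boundary curves $y_i$, reached along disjoint arcs. Any two of them commute, since one can be transferred to another point. Their product, in a suitable order, is the push around the other $k-1$ points and the $g$ handles. So
$$B_1\cdots B_n=\tau^{2(k-1+g)}.$$

Now bring a strand next to $y_i$ and resolve its crossing with $y_i$. This gives $y_i=T_i+T_i^{-1}$, where $T_i$ is $A^{\pm1}$ times the push around $y_i$ framed by the tangent vector of $y_i$. Thus
$$T_i=\pm\tau^{\epsilon+3\epsilon'\operatorname{rot}(y_i)}B_i,$$
where $\epsilon,\epsilon'$ are universal signs and $\operatorname{rot}$ is the rotation number relative to the vector field. If $R$ is a disk, the quotient algebra is $\mathbb{Q}(A)$ and $y_1=-A^{2k+2}-A^{-2k-2}$. This forces $\epsilon=\epsilon'=1$. In general the rotation numbers add up to $\chi(R)$, so
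$$T_1\cdots T_n=\pm\tau^{2(k-1+g)+n+3\chi(R)}=\pm\tau^{2(k+\chi(R))}.$$
Hence one of the commuting factors of $P_k(y_1,\dots,y_n)$ vanishes.
\end{proof}

The cutting argument in the next proof is adapted from the one used for surfaces by Muller \cite{mu}.

\begin{proof}[Proof of Lemma \ref{absorb}]
Let $U$ be a neighborhood of the vertices disjoint from $S$, $\gamma$ and the $c_e$. An \emph{edge tangle} is a tangle with endpoints in $U$ which, outside $U$, consists of parallel strands running along drilled edges or boundary edges. It lies in a collar of the boundary. Its weight is the sum of the weights of these edges over all strands. A \emph{standard tangle} is an edge tangle made of parallel arcs along edges and nothing else. Sliding endpoints within $U$ does not affect weights, and we do so freely.

We claim that for a suitable standard tangle $V$ along interior edges, $V\cup L$ is a combination of edge tangles of weight at most $k/D+\operatorname{weight}(V)$. Here $V$ lies between $L$ and the boundary.

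Suppose that $L$ crosses an interior face. The region of the face minus $S$ which contains the crossing point touches at least two sides, so it touches an interior edge $e$. Slide the point within this region until it is close to $e$. Add one strand along $e$, lying in the face, and resolve its crossing with $L$. In each smoothing the two halves of the new strand can be pushed off the face to opposite sides. This removes one intersection with the face and adds exactly $Dw_e$ intersections with $S$.

Repeat this step. Different terms may require different strands, but extra strands along edges do no harm. So we are reduced to tangles which lie inside the tetrahedra and end near their vertices.

Flatten a tetrahedron onto a square so that all its normal disks are vertical. Resolve the crossings of the projection, remove circles, and pull the arcs tight. This does not increase the number of intersections with $S$. Each remaining arc either returns to its corner or is parallel to an edge $e$ and meets $S$ in $Dw_e$ points. The claim follows.

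Finally, let $a$ be a collar link with $j_e(a)$ large whenever $w_e>0$. We may also make $j_e(a)$ large when $w_e=0$, by an isotopy which does not change $w\cdot j(a)$. Pull some strands of $a$ inward to form $V$. Substituting the claim gives $\deg_w(aL)\le w\cdot j(a)+k/D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduce}]
We show that some standard tangle $V$, with strands only along edges of positive weight, is a combination of edge tangles of smaller weight.

In case (a), push a strand along the longest side across the face.

In case (b) we may assume (T). Some pair of opposite edges then has a larger sum than both other pairs, and by (T) both of its weights are positive. Push a strand from each of these two edges into the tetrahedron and resolve their crossing. The smoothings run along the other two pairs.

In case (c), let $\kappa$ be a wave of the curve system $\beta$, with ends on $f$. Take a strand along $\partial F$ on the side of $\kappa$. The disk of the wave lies in $Y$, so it misses the edges in $E_1$. Push the strand across this disk, so that it follows $f$ without crossing it. The result lies in a collar $\partial Y\times[0,1]$ and meets $\beta\times[0,1]$ in two points fewer than before.

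Now repeat the proof of Lemma \ref{absorb}. The walls $e\times[0,1]$ over the edges of $\partial Y$ take the place of the faces, the prisms over its triangles take the place of the tetrahedra, and $\beta\times[0,1]$ takes the place of $S$. The strand crosses only walls which $f$ crosses, so only strands along edges of positive weight are added. This gives $V$.

If $N$ is large and $j_e(a)$ is large whenever $w_e>0$, then $a\lambda^N$ has as many strands as we like along every edge of positive weight, and these can be pulled inward. Each substitution for a copy of $V$ uses boundedly many of them and lowers the weight by a definite amount. After enough substitutions the weight has dropped by $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Suppose that there is no such surface. Let $\ell$ be the denominator of $r$.

Apply Lemma \ref{algebra} to $X_1$, with $E=E_1$ and $u_\gamma=1$, to get $W_1$ and $C_1$. Call a weight \emph{regular} if it satisfies none of the conditions of Lemma \ref{reduce}. For each regular $u\in W_1$, extended by zero, apply Lemma \ref{algebra} to $X_2$ with $E=E_2\setminus E_1$. Let $W_2$ be the union of the resulting sets, and let $C_2\geq 0$ bound the constants. Fix an integer $\mu>C_1+C_2$.

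Let $w\in W_2$ be regular. A multiple $Dw$ gives an orientable normal surface $S$ whose boundary consists of copies of $\gamma$. Its trace has no wave, because $w$ restricts to a regular weight on $Z_1$. This remains true when the closed components are discarded. By our assumption, some component $S'$ with $n_0\ge1$ boundary curves has
\begin{equation}\label{bad}
\chi(S')<x\,n_0\ell .
\end{equation}

The link $\lambda^N$ meets $S$ in $Dk_0$ points and meets $R=S'\cap Z_2$ in $n_0k_0$ points. Let $p_w$ be the product of the polynomials $P_k$ for $R$ over $n_0k_0-D\mu<k\le n_0k_0$. It is a polynomial in $\gamma$ and the $c_e$. By Lemma \ref{euler}, $p_w\lambda^N$ is a combination of links which meet $S$ in at most $D(k_0-\mu)$ points. By Lemma \ref{absorb}, $p_w\lambda^N\prec_w k_0-\mu$.

Let $p$ be the product of all the $p_w$, and put $\xi=p\lambda^N$ with $N$ large. The curves $\gamma$ and $c_e$ have degree zero for every weight, so the other factors of $p$ preserve these estimates. With Lemma \ref{reduce} we get
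$$\xi\prec_w k_0-\mu$$
in $X_2$ for every $w\in W_2$. The same holds in $X_1$ for every $w\in W_1$ that is not regular.

Now let $u\in W_1$ be regular, and let $a$ be a collar link of $Z_1$ with $j_e(a)$ large whenever $u_e>0$. Regard $a$ as a collar link of $Z_2$. By Lemma \ref{algebra}, $a\xi\in X_2$ has a representative disjoint from the $c_e$, $e\in E_2\setminus E_1$, of $u$-degree at most $u\cdot j(a)+k_0-\mu+C_2$. When these edges are filled back in, the curves around interior vertices become scalars. Hence $\xi\prec_u k_0-\mu+C_2$ in $X_1$.

This estimate now holds for all of $W_1$. Applying Lemma \ref{algebra} in $X_1$ and filling in the remaining edges, we obtain a relation
\begin{equation}\label{relation}
p_0(\gamma)\,\lambda^N=\eta\qquad\text{in }\cS(M).
\end{equation}
Here $p_0$ is $p$ with every $c_e$ replaced by $-A^2-A^{-2}$, and $\eta$ is a combination of multicurves on $\partial M$ which meet $\gamma$ in at most $k_0-1$ points.

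We claim that for large $N$ the polynomial $p_0(t+t^{-1})$ is nonzero and has no Puiseux series root with $|d(t)|=2(k_0+x\ell)$. If $S'$ meets the interior edges in $n'$ points, then the factors coming from $p_w$ are
$$t^{2m}A^{4m'}-A^{4(k+\chi(S')-n')},\qquad |m|\le n_0,\quad |m'|\le n'.$$
Such a factor can vanish only if
$$m\,d(t)=2\bigl(n_0k_0+\chi(S')-h\bigr),\qquad 0\le h\le D\mu+2n'.$$
For large $k_0$ this excludes $m=0$. If $|d(t)|=2(k_0+x\ell)$, it forces $|m|=n_0$ and $xn_0\ell=\chi(S')-h$, contrary to (\ref{bad}). This proves the claim. We fix such an $N$.

It remains to apply (\ref{relation}) to the sequence $\psi(n)=\pm A^{rn^2}J_K(n)$ of the empty link. By the definition of $(r,x)$, the numbers $d(\psi(n))+2xn$ have a finite lower limit. A curve of slope $m/l$ meets $\gamma$ minimally in $\ell|m-rl|$ points. Let $\psi_1$ be the sequence of $\lambda^N$. Each curve of $\lambda^N$ has one dominant term in (\ref{action}), so
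$$\nu(n)=d(\psi_1(n))+2(x+k_0/\ell)\,n$$
also has a finite lower limit. Similarly, the sequence of $\eta$ has lowest exponent at least $-2(x+(k_0-1)/\ell)\,n-O(1)$.

The curve $\gamma$ acts as $\pm(t+t^{-1})$, where $t$ shifts $n$ by $\ell$. So the left side of (\ref{relation}) gives a finite sum $\sum_i f_i\,\psi_1(n+i\ell)$ with $f_i\in\mathbb{Q}(A)$. By the claim and the Newton polygon, $d(f_i)-2(k_0+x\ell)\,i$ is smallest for exactly one index $i_0$. Let $n\to\infty$ in such a way that $\nu(n+i_0\ell)$ tends to the lower limit of $\nu$. Then the term $i_0$ cannot cancel, and the sum has lowest exponent $-2(x+k_0/\ell)\,n+O(1)$. This contradicts the estimate for $\eta$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Compressing $F$ and discarding any closed component lowers $b_1(F)$ and keeps the slope. So it is enough to prove the inequality, and to study equality, when $F$ has no compressing disk. Put $b=b_1(F)\ge1$, and let $S$ be the surface of Theorem \ref{normal}.

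Each component of $S$ has at least one sheet, so $x\le\chi(S)/s\le1$. If $r-r_F<2$, the inequality of Theorem \ref{thmmain} therefore holds strictly. From now on we assume that $r-r_F\ge2$.

The surfaces $S$ and $F$ meet in $Q=s(r-r_F)/2$ arcs and some circles. The circles are two-sided and normal in $F$. They are essential in $F$, which has no interior vertex, so their lifts bound no disks in $Y$. Let $\beta$ be the trace of $S$, and let $\cD$ be the set of components of $\beta$ which bound disks in $Y$. Each of them crosses $\bA$. Cutting $S$ along $F$ gives $xs\le\chi(S)\le|\cD|-Q$, that is,
\begin{equation}\label{count}
\rho(K)\le\frac{r_F}2+\frac{|\cD|}s-1 .
\end{equation}

\begin{lemma}\label{disks}
$|\cD|\le s(b+1)$.
\end{lemma}

\begin{lemma}\label{onesheet}
If $|\cD|=s(b+1)$, then $K$ has a spanning surface $\Sigma$ with
$$(r_\Sigma-r_F)/2\ge b_1(\Sigma)+b_1(F).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{disks}]
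Let $\Lambda$ be the graph dual to $\cD$ in $\partial Y$. Call a vertex \emph{planar} if its region has genus zero. Every simple closed curve in such a region bounds a disk in $Y$. In particular the region contains no other component of $\beta$. For a subgraph $\Lambda'$ put
$$\omega(\Lambda')=\#\{\text{planar vertices}\}-(1-1/s)\,\#\{\text{edges}\}.$$
The sum of $1-\text{genus}$ over all regions is $|\cD|+1-b$, so $\omega(\Lambda)\ge 1-b+|\cD|/s$. We will show that $\omega(\Lambda)\le2$.

The $2Q$ arcs of $\beta\cap\bA$ cut $\bA$ into strips. A meridian of $K$, cut at a point of $\partial F\setminus\partial S$, is an arc in $\bA$ which crosses $s$ consecutive arcs of $\beta$. It gives a walk in $\Lambda$ with at most $s$ edges, which we call a \emph{window}. We need two facts about windows.

First, \emph{a window does not backtrack at a planar vertex}. Otherwise some strip in that region would touch one curve of $\cD$ twice from the same side. The two copies of the vertex on $\partial\bA$ are $s$ strips apart, and $0<s<2Q$. So one end of this strip contains no vertex, and that end would be a wave.

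Second, let $\alpha$ be an arc of $S\cap F$, with lifts $\alpha_1,\alpha_2\subset\partial Y$. An arc in $F$ parallel to $\alpha$ determines a closed curve in $\partial Y$, made of its two lifts and two meridional arcs. So it determines a closed walk made of two windows. We claim that \emph{the two sides of $\alpha$ give the same closed walk, with its division into two windows shifted by one crossing of $\beta$}.

Indeed, at each of the four ends of $\alpha_1$ and $\alpha_2$, the curve $\beta$ veers to the same hand of the meridian as it enters $\bA$. So at the two ends of $\alpha_i$ it veers to opposite sides of $\alpha_i$. Both closed curves therefore cross, in the same cyclic order, the component through $\alpha_1$, then $s-1$ arcs, then the component through $\alpha_2$, then $s-1$ arcs. The crossings belonging to $\alpha_1$ and $\alpha_2$ come first in the two windows on one side of $\alpha$, and last in the two windows on the other.

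Now start with the subgraph made of one window and all nonplanar vertices. A window with $m\le s$ edges has at most $m+1$ vertices, so this subgraph has $\omega\le1+m/s\le2$. Travel once around $\partial F$. On reaching an end of an arc $\alpha$, we already have the window just before it. Add the other window on the same side of $\alpha$. Its endpoints are already present, and by the second fact we then have the next window along $\partial F$. In the end we have all of $\Lambda$.

Each window is added in stages. A stage leaves the present subgraph and runs until it first meets a vertex seen before. The intermediate vertices are new, hence planar, so the walk does not backtrack there. A stage thus adds $m\le s$ edges and $m-1$ vertices, and changes $\omega$ by $m/s-1\le0$. Hence $\omega(\Lambda)\le2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{onesheet}]
Every vertex of $\Lambda$ is planar, since otherwise we could start with a window through a nonplanar vertex and get $\omega(\Lambda)\le1$. So $\beta=\cD$, and $S\cap F$ consists of arcs. Give each edge length $1/s$. Then $\Lambda$ has length $b+1$ and Euler characteristic $1-b$, and $\omega$ is length plus Euler characteristic.

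Thicken the $Q$ arcs to bands, and call the remaining pieces of $F$ \emph{faces}. The proof of Lemma \ref{disks} shows that the map collapsing $\partial Y$ onto $\Lambda$ can be arranged to be a model in the following sense, with all widths equal to $1/s$.

A \emph{model} is a map $\varphi$ from $\partial Y$ onto a graph $\Lambda$ with edges of length $1/s$, total length $b+1$ and Euler characteristic $1-b$, which has three properties.
\begin{enumerate}
\item A loop that $\varphi$ makes null-homotopic is null-homotopic in $Y$.
\item Each lift of a face goes to a vertex. Along each arc in which a face meets $\partial F$, the meridional arcs all go to one immersed path of length $1$, again called a window.
\item The $i$-th band has a \emph{width} $a_i\ge0$ in $\frac1s\mathbb{Z}$ and a unit speed immersed loop $z_i:\mathbb{R}/2\mathbb{Z}\to\Lambda$. As an arc moves across the band, a parameter $t$ runs linearly from $0$ to $a_i$. The two lifts of the arc go to $z_i(t)$ and $z_i(t+1)$, and the two meridional arcs go to the halves of $z_i$ between these points.
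\end{enumerate}
In (3), the direction across the band and the orientation that $z_i$ gives to the closed curve are required to be those of the initial model. Choose a model for which $(a_1,\dots,a_Q)$ is lexicographically least.

The travel around $\partial F$ works in any model, and it may start from any subgraph containing a window. So every such subgraph has $\omega\ge\omega(\Lambda)=2$. It follows that windows are embedded, and that two windows with the same endpoints either coincide or meet only there. It also follows that every stage has length exactly $1$. Thus $\Lambda$ is built from one window by successively attaching windows along their endpoints. We call these $b+1$ windows \emph{ears}.

All windows of a face have the same two endpoints, which we call the \emph{pair} of the face. A point is \emph{special} if it belongs to some pair. Ears are attached at special points. We claim that no ear has a special point in its interior.

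Suppose otherwise. Let $\varepsilon$ be the last such ear, let $u$ be a special point inside it, and let $P$ be a pair containing $u$. The interior points of later ears are not special and have valence two. So a window which meets the interior of a later ear equals that ear. A window with endpoints $P$ is therefore either a later ear, or one of at most two windows which leave $u$ along $\varepsilon$.

Let $T$ be the set of faces with pair $P$. Not every face is in $T$, since $u$ is not an endpoint of the first ear. A band joining a face in $T$ to a face outside $T$ has nonintegral width. Neither of its two windows with endpoints $P$ can be a later ear, for the other face would then have a special point inside that ear. Hence both windows leaving $u$ along $\varepsilon$ exist, and every such band has the same loop $z$, their union.

Now rotate $P$ along $z$ by $\pm1/s$. Move the lifts of the faces in $T$ with it, and also the attaching points of the later ears with endpoints $P$. Windows of other faces avoid the interiors of these ears and are unaffected. A band with both sides in $T$ keeps its width. The width of a band with exactly one side in $T$ changes by $\pm1/s$, and it stays nonnegative because it was not an integer.

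Sliding the attaching points preserves the length and is a homotopy equivalence, under which $\varphi$ changes by a homotopy. So both rotations give models. Their width vectors differ from ours by opposite nonzero vectors, and one of them is lexicographically smaller. This proves the claim.

It follows that $\Lambda$ consists of $b+1$ ears joining the same two points, and that all widths are integers. Let $\beta^*$ be the preimage of the midpoints of the ears. It has at least $b+1$ components. By (1) and Dehn's lemma they bound disjoint disks in $Y$. Over $F$, the system $\beta^*$ consists of both lifts of $a_i$ parallel arcs in the $i$-th band, for each $i$. So the disks fit together to a properly embedded surface $\Sigma\subset M$ with
$$\chi(\Sigma)\ge b+1-\sum a_i .$$
The boundary of $\Sigma$ meets every meridian once. It crosses $\partial F$ in $2\sum a_i$ points, all in the same direction as $\partial S$ does. Every disk touches $\partial M$, so $\Sigma$ is connected. Thus $\Sigma$ is a spanning surface, and
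$$(r_\Sigma-r_F)/2=\sum a_i\ge b_1(\Sigma)+b. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The inequality follows from (\ref{count}) and Lemma \ref{disks}. If equality holds, then $|\cD|=s(b+1)$. By (\ref{GL}), the surface of Lemma \ref{onesheet} satisfies
$$\sigma(\Sigma)-\sigma(F)=(r_\Sigma-r_F)/2\ge b_1(\Sigma)+b_1(F).$$
So $\Sigma$ is positive definite and $F$ is negative definite. By Greene's theorem they are isotopic to the checkerboard surfaces of an alternating diagram.

Conversely, if $K$ is alternating and $F$ is negative definite, then $\rho(K)=-\sigma(K)=r_F/2+b_1(F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgenus}]
Apply Theorem \ref{thmmain} to minimal genus Seifert surfaces of $K$ and $\bar K$, which have slope zero. If equality holds, the Seifert surface is a checkerboard surface of an alternating diagram. Conversely, a special alternating knot has a definite Seifert surface, so $\max\{\rho(K),\rho(\bar K)\}=|\sigma(K)|=2g(K)$.
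\end{proof}

\begin{proof}[Proof of Corollary \ref{corad}]
The statement is unchanged by mirroring, and by (\ref{adequate}) an $A$-adequate knot has a surface $F$ as described. For this $F$, Theorem \ref{thmmain} reads $\rho(K)\le-\rho(\bar K)$, and equality implies that $K$ is alternating. For an alternating knot $\rho(K)+\rho(\bar K)=-\sigma(K)+\sigma(K)=0$. Finally, Jones period one and (\ref{span}) give $\rho(K)+\rho(\bar K)=c+(2-c)-2=0$, and alternating knots are known to satisfy both conditions \cite{k}.
\end{proof}

\end{document}
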